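\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fL}{\mathfrak L}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\sU}{\mathscr U}\newcommand{\sB}{\mathscr B}
\newcommand{\BA}{\mathbb A}\newcommand{\BH}{\mathbb H}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Den}{Den}\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
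\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gram}{Gram}\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A higher Siegel--Weil formula for ramified unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X'\to X$ be a double cover of curves over a finite field of odd characteristic, with arbitrary branch locus. We construct special cycles on smooth moduli stacks of Hermitian shtukas of rank $n$ with $r$ legs, where the legs may meet the ramification points. For all $n$ and $r$ we prove an equality between
\begin{enumerate}
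\item the degree of a nonsingular special cycle of virtual dimension zero;
\item the $r$-th central derivative of the corresponding normalized Fourier coefficient of a Siegel Eisenstein series on $\mathrm U(n,n)$.
\end{enumerate}
For \'etale covers this is a theorem of Feng, Yun and Zhang. Our proof turns both sides into functions on an orthogonal or symplectic Lie algebra, and shows that their Fourier transforms are supported on the elements of square zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix a finite field $k=\mathbb F_q$ with $q$ odd, and a morphism $\nu:X'\to X$ of degree two between smooth, projective, geometrically connected curves over $k$. Write $F'/F$ for the extension of function fields, $\sigma$ for its involution, and $\eta$ for its quadratic character.

When $\nu$ is \'etale, Feng, Yun and Zhang \cite{FYZ1} expressed every central derivative of a nonsingular Fourier coefficient of the Siegel Eisenstein series as the degree of a special cycle on a moduli stack of shtukas. The subsequent papers \cite{FYZ2,CH,FHM} keep the \'etale hypothesis, which excludes all the covers of $\mathbb P^1$ considered here. Over $p$-adic fields, where the formula concerns the first derivative, the unramified case is due to Li and Zhang \cite{LZ}. The ramified case required separate work: see Li--Liu \cite{LL} and Yao \cite{Yao} for exotic smooth models, and He--Li--Shi--Yang \cite{HLSY} for Kr\"amer models.

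We prove the formula for an arbitrary $\nu$, in every rank and for derivatives of every order. We first describe the objects that enter it.

\subsubsection{Hermitian shtukas}
When $\nu$ ramifies, there are two natural line bundles in which a Hermitian form can take values. We fix a sign $\ep$ and an integer $n\ge1$, and set
\[
\fL=\begin{cases}\omega_{X'}&\text{if }\ep=+,\text{ in which case $n$ is required to be even;}\\
\nu^*\omega_X&\text{if }\ep=-,\text{ in which case $n$ is arbitrary.}\end{cases}
\]
For a vector bundle $\cE$ on $X'$ put $\cE^\vee=\sigma^*\mathcal Hom(\cE,\fL)$. An $\fL$-valued Hermitian form on $\cE$ gives a map $\cE\to\cE^\vee$, and $\cE$ is \emph{self-dual} if this is an isomorphism. At a ramification point, the fiber of a self-dual bundle is symplectic if $\ep=+$, which explains the parity condition, and orthogonal if $\ep=-$.

In \S\ref{s:sht} we define a stack $\Sht^r\to X'^r$ of chains of elementary modifications
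\[
\cF_0\supset\cF_1^\flat\subset\cF_1\supset\cdots\supset\cF_r^\flat\subset\cF_r\cong{}^\tau\cF_0
\]
of self-dual bundles $\cF_i$ of rank $n$, where ${}^\tau$ is the Frobenius twist. It is smooth over $k$ of dimension $rn$.

\subsubsection{The special cycles}
Let $\cE$ be a bundle of rank $m$ on $X'$ with an $\fL$-valued Hermitian form $a$. The special cycle $\cZ^r_\cE(a)$ parametrizes shtukas together with compatible maps $\cE\to\cF_i^\flat$ that induce the form $a$. It has a virtual fundamental class of dimension $r(n-m)$. We call $a$ \emph{nonsingular} if $\cE\to\cE^\vee$ is injective.

\subsubsection{The Eisenstein series}
Choose a character $\chi$ of $F'^\times\backslash\BA_{F'}^\times$ restricting to $\eta^n$ on $\BA_F^\times$. In \S\ref{s:an} we define a normalized Siegel Eisenstein series $E(g,s)$ on $\mathrm U(n,n)$, with center $s=0$. At each place, its section is a weighted sum of the Siegel--Weil sections of the self-dual lattices of rank $n$.

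If $\cE$ has rank $n$, we identify its generic fiber with $F'^n$ and choose $\alpha\in\GL_n(\BA_{F'})$ whose columns generate the completed stalks of $\cE$. A form $a$ on $\cE$ then indexes a Fourier coefficient $E_a(m(\alpha),s)$, where $m(\alpha)$ lies in the Siegel Levi subgroup.

\subsubsection{The formula}
\begin{theorem}[Main result, global form]\label{th:main}
Let $\cE$ be a vector bundle of rank $n$ on $X'$ with a nonsingular $\fL$-valued Hermitian form $a$. For every $r\ge0$, the cycle $\cZ^r_\cE(a)$ is projective over $k$, and
\[
\deg[\cZ^r_\cE(a)]=\frac{\chi(\sigma\det\alpha)\,q^{-n\deg\cE/2}}{(\log q)^r}\Big(\frac{d}{ds}\Big)^rE_a(m(\alpha),s)\Big|_{s=0}.
\]
\end{theorem}

We deduce this from an identity on a finite Lie algebra. Let $V$ be a $k$-vector space of dimension $2d$ with a nondegenerate form, symmetric if $\ep=+$ and alternating if $\ep=-$. Let $\fg$ be the Lie algebra of its isometry group. For $e\in\fg$, the $e$-stable Lagrangians form a projective scheme $Y_e$. The incidence relation between Lagrangians gives an operator $C$ on its cohomology (\S\ref{ss:model}).

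On the other hand, $V$ is a $k[y]$-module with $y$ acting as $e$. Using the ramified cover $y\mapsto y^2$ of the affine line, decompose it as $\bigoplus_wV_w$ over the closed points $w$ of $\operatorname{Spec}k[y^2]$. Each $V_w$ has a local density polynomial $\Den(T,V_w)$ (Definition \ref{d:den}). Put
\begin{equation}\label{GD}
G_e(t)=\Tr\big(\Fr\circ\exp(tC),\,H^*(Y_e\otimes\bar k,\Ql)\big),\qquad D_e(T)=\prod_w\Den(T^{\deg w},V_w).
\end{equation}

\begin{theorem}[Main result, local form]\label{th:local}
For all $e\in\fg(k)$ we have $G_e(t)=\exp(dt)\,D_e(\exp(-2t))$.
\end{theorem}

Nilpotent elements $e$ account for the ramified places in Theorem \ref{th:main}.

\begin{remark}
For $\ep=+$ the Hecke stack is smooth over $X'$, as for the exotic smooth models of \cite{LL}. For $\ep=-$ it is a blow-up, as for the Kr\"amer model. The identity of \cite{HLSY} for the Kr\"amer model has correction terms, and Theorem \ref{th:main} has none. The two settings differ, however: our maps must factor through $\cF_i^\flat$, and our section involves both self-dual lattices at a ramified place. We do not compare the two formulas. Singular forms $a$ and characteristic two are not treated here.
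\end{remark}

\subsection{What is new}
\subsubsection{} Writing an intersection number on shtukas as the trace of a power of an incidence operator is a technique of Yun and Zhang \cite{YZ1,YZ2}. It was adapted to unitary groups in \cite{FYZ1}, where Hermitian torsion sheaves are also related to orthogonal Lie algebras. We follow these ideas in \S\ref{s:int}, and we define virtual classes by the derived method of \cite{FYZ2}. Proposition \ref{p:CY} is a formula of Cho--Yamauchi type \cite{CY}. Its unramified cases are in \cite{LZ,FYZ1}, and the $p$-adic analogue of its ramified case with $\ep=+$ is in \cite{LL}.

\subsubsection{} The comparison of the two sides is new. In \cite{FYZ1} it rests on realizing the terms of the Cho--Yamauchi formula as traces on Springer sheaves. At a ramified place that method would call for Green functions of types C and D. We avoid computing these. Both sides of Theorem \ref{th:local} are shown to lie in a space of functions on $\fg(k)$ of dimension at most $d+1$, defined by a condition on the Fourier transform. It then suffices to compare them at a few regular elements. For \'etale covers this gives another proof of the formula of \cite{FYZ1}.

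On the geometric side, the condition comes from the Fourier transform calculation that underlies Springer's theory \cite{Sp}. On the analytic side it comes from the substitution $\beta\mapsto\beta(1+c\beta)^{-1}$ in Siegel's singular series. That this preserves denominators is known in linear systems theory as the feedback invariance of the McMillan degree. Support conditions on a different Fourier transform, taken on a $p$-adic Hermitian space, are central to \cite{LZ,LL}.

\subsection{Notation}
We also write $\bar x$ for $\sigma x$. Hermitian forms are antilinear in the first variable. For a closed point $v$ of $X$, let $\cO_v,F_v,k_v$ be the completed local ring, its fraction field and its residue field, and let $q_v=\#k_v$. The completions along $\nu^{-1}(v)$ are $\cO'_v$ and $F'_v$. We choose coordinates
\begin{equation}\label{coord}
\cO_v=k_v[[\varpi]],\qquad\cO'_v=\cO_v[y],\qquad y^2=c_v+\varpi,\qquad\bar y=-y,
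\end{equation}
where $c_v\in k_v$ is $1$, a nonsquare, or $0$, according as $v$ is split, inert or ramified. Put $\delta=1$ if $\ep=+$ and $\delta=y$ if $\ep=-$. Then $\delta\,dy$ generates $\fL_v$.

Fix a nontrivial character $\psi_0$ of $k$, a prime $\ell\nmid q$, and an isomorphism $\Ql\cong\mathbb C$. The symbol $\Fr$ denotes the $q$-power Frobenius morphism and its action on cohomology. Traces on graded spaces are alternating.

\section{The analytic side: Eisenstein series and local densities}\label{s:an}

\subsection{Hermitian lattices}
Fix a place $v$. An \emph{integral lattice} is a finite free $\cO'_v$-module $L$ with a nondegenerate $\fL_v$-valued Hermitian form. Its discriminant module is $Q=L^\vee/L$. A submodule $I=L'/L$ of $Q$ is \emph{isotropic} if $L'$ is integral, and then $I^\perp=L'^\vee/L$. Let $\tau(Q)$ be the least number of generators of $Q$ over $\cO'_v$.

For even $i$ put $\eta_i=1$. For odd $i$ put $\eta_i=1,-1,0$ according as $v$ is split, inert or ramified.

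\begin{defn}\label{d:den}
The density polynomial of $Q$ is
\[
\Den(T,Q)=\sum_{I\subset Q\text{ isotropic}}T^{\dim_{k_v}I}\prod_{i=0}^{\tau(I^\perp/I)-1}(1-\eta_iq_v^iT).
\]
\end{defn}

Let $\fm$ be the Jacobson radical of $\cO'_v$. The reduction $\overline L=L/\fm L$ carries a form. It is Hermitian if $v$ is unramified. If $v$ is ramified, it is alternating for $\ep=+$ and symmetric for $\ep=-$. By Hensel's lemma, self-dual lattices are classified by their reductions.

For a nondegenerate such space $W$ of rank $N$, with isometry group $G$, put $o(W)=q_v^{-\dim G}\#G(k_v)$. The formulas for the orders of $\GL_N$, $\mathrm U_N$, $\mathrm{Sp}_N$ and $\mathrm O_N$ give
\begin{equation}\label{mass}
\sum_{W}\frac1{o(W)}=\frac1{z(N)},\qquad z(N):=\prod_{i=1}^N(1-\eta_iq_v^{-i}).
\end{equation}
The sum is over isomorphism classes of rank $N>0$, and $N$ is even in the alternating case. There is one class, except in the symmetric case, where there are two. For these, $o(W)=2z(N)$ if $N$ is odd, and $o(W)=2z(N)/(1\pm q_v^{-N/2})$ if $N$ is even.

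Let $\BH$ be the self-dual hyperbolic plane. For a self-dual lattice $M$ of rank $n$, the same formulas show that there is a polynomial $\gamma_M(s)$ in $q_v^{-s}$, with nonzero constant term, such that
\[
\gamma_M(j)=o(\overline{M\oplus\BH^j})/z(2j)\qquad(j=0,1,2,\dots).
\]
Outside the symmetric case, $\gamma_M(s)=\prod_{i=1}^n(1-\eta_iq_v^{-i-2s})$.

\subsection{Local sections}
In $\mathrm U(n,n)$ write
\[
m(\alpha)=\begin{pmatrix}\alpha&0\\0&{}^t\bar\alpha^{-1}\end{pmatrix},\qquad u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad w_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
with $b\in\Herm_n(F_v)$. Let $I_v(s)$ be the unnormalized induction of $\chi(\det\alpha)|\det\alpha|_{F'}^{s+n/2}$ from the Siegel parabolic subgroup $P$.

Hermitian matrices $a$ whose entries are differentials are paired with $\Herm_n(F_v)$ by $\langle a,b\rangle=\Tr_{k_v/k}\Res_v\tr(ab)$. Let $A_v$ be the lattice of those with entries in $\fL_v$. Its annihilator is $B_v=\{b:\delta b\text{ is integral}\}$. We give $A_v$ and $B_v$ volume one.

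For a self-dual lattice $M$, define the Gauss integral
\[
g_M(b)=\int_{M^n}\psi_0\langle\Gram(x),b\rangle\,dx,\qquad\vol(M^n)=1.
\]
It is multiplicative in orthogonal sums. For $M=\BH$, integration over one isotropic line gives
\begin{equation}\label{gH}
g_\BH(b)=[\cO_v'^n+\delta b\,\cO_v'^n:\cO_v'^n]^{-1}.
\end{equation}

If $M$ has rank $n$, there is a section $\Phi_M(\cdot,s)\in I_v(s)$ with
\[
\Phi_M(w_0u(b),s)=g_M(b)\,g_\BH(b)^s.
\]
Indeed, take a suitable multiple of the Siegel--Weil section $g\mapsto(\omega_\chi(g)\mathbf 1_{M^n})(0)$ in $I_v(0)$, where $\omega_\chi$ is the Weil representation \cite{Ku}. Multiply it by $\vol(g_{21}\cO_v'^n+\delta g_{22}\cO_v'^n)^{-s}$, where $(g_{21},g_{22})$ is the bottom block row of $g$ and $\vol(\cO_v'^n)=1$. Our local section is
\[
\Phi_v(g,s)=\sum_M\gamma_M(s)^{-1}\Phi_M(g,s),
\]
summed over the one or two classes of self-dual lattices of rank $n$.

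\subsection{Calculation of the local Whittaker integrals}
\begin{prop}\label{p:CY}
Let $a\in A_v$ be the Gram matrix of an integral lattice $L$ with discriminant module $Q$. For $\operatorname{Re}s\gg0$,
\[
\int_{\Herm_n(F_v)}\Phi_v(w_0u(b),s)\,\psi_0(-\langle a,b\rangle)\,db=\Den(q_v^{-2s},Q).
\]
\end{prop}
\begin{proof}
By \eqref{gH}, the left side is a convergent power series in $q_v^{-s}$. So we may assume that $s=j$ is a large integer, with $2j>n$. Put $T=q_v^{-2j}$, $M_j=M\oplus\BH^j$ and $N=n+2j$. By Fourier inversion the left side is $\sum_M\gamma_M(j)^{-1}\mu(M_j,L)$. Here $\mu(M_j,L)$ is the density at $a$ of the image under $\Gram$ of the probability measure on $\Hom(L,M_j)$.

Sort the maps $L\to M_j$ with Gram matrix near $a$ by the saturation $L'\supset L$ of their image, which is an integral lattice. The index of $\Hom(L',M_j)$ in $\Hom(L,M_j)$ is $[L':L]^N$. The $\fL_v$-valued forms on $L'$ have index $[L':L]^n$ among those on $L$. Hence
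\[
\mu(M_j,L)=\sum_{L'}T^{\dim_{k_v}L'/L}\mu^{\rm prim}(M_j,L'),
\]
where $\mu^{\rm prim}$ counts only the maps that are injective modulo $\fm$.

Let $x$ be such a map. Since $M_j$ is self-dual and $2$ is invertible, the differential of $\Gram$ at $x$ sends $\Hom(L',\fm^iM_j)$ onto the forms with values in $\fm^i\fL_v$, for each $i\ge0$. The quadratic term has values in $\fm^{2i}\fL_v$. By Hensel's lemma, $\Gram$ carries the uniform measure on the residue class of $x$ to the uniform measure on the residue class of $\Gram(x)$. It follows that
\[
\mu^{\rm prim}(M_j,L')=q_v^{-\dim\mathrm{Emb}}\,\#\mathrm{Emb}(k_v),
\]
where $\mathrm{Emb}$ is the smooth variety of injective isometries $\overline{L'}\to\overline{M_j}$.

The radical of $\overline{L'}$ has rank $\tau=\tau(L'^\vee/L')$. By Witt's theorem $\mathrm{Emb}(k_v)$ is a single orbit. The stabilizer is an extension, by a connected unipotent group, of the isometry group of a nondegenerate space $W$ of rank $N-n-\tau=2j-\tau$. So $\mu^{\rm prim}(M_j,L')=o(\overline{M_j})/o(W)$. By Witt cancellation, $W$ runs once through all classes of its rank as $M$ varies. Thus \eqref{mass} gives
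\[
\sum_M\frac{\mu^{\rm prim}(M_j,L')}{\gamma_M(j)}=\frac{z(2j)}{z(2j-\tau)}=\prod_{i=0}^{\tau-1}(1-\eta_iq_v^iT).
\]
Summing over $L'$ finishes the proof.
\end{proof}

\subsection{The global Fourier coefficients}
For almost all $v$, the section $\Phi_v$ is $\prod_{i=1}^nL_v(2s+i,\eta^i)$ times the normalized spherical section. Put $\Phi=\prod_v\Phi_v$, and define by meromorphic continuation
\[
E(g,s)=q^{ns\deg\fL/2}\sum_{\gamma\in P(F)\backslash\mathrm U(n,n)(F)}\Phi(\gamma g,s).
\]
Let $E_a(g,s)$ be the integral of $E(u(b)g,s)\psi_0(-\langle a,b\rangle)$ over $\Herm_n(F)\backslash\Herm_n(\BA_F)$, for the product of the local measures.

\begin{cor}[of Proposition \ref{p:CY}]\label{c:Ea}
In the setting of Theorem \ref{th:main}, let $Q=\cE^\vee/\cE=\bigoplus_vQ_v$ and $2d=\dim_kQ$. Then
\[
\chi(\sigma\det\alpha)\,q^{-n\deg\cE/2}\,E_a(m(\alpha),s)=q^{ds}\prod_v\Den(q_v^{-2s},Q_v).
\]
\end{cor}
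\begin{proof}
Since $a$ is nonsingular, only the open Bruhat cell contributes. So $E_a(m(\alpha),s)$ is $q^{ns\deg\fL/2}$ times the integral of $\Phi(w_0u(b)m(\alpha),s)\psi_0(-\langle a,b\rangle)$ over $\Herm_n(\BA_F)$. The substitution $b\mapsto\alpha b\,{}^t\bar\alpha$ replaces $a$ by ${}^t\bar\alpha a\alpha$ and produces the factor $\chi(\sigma\det\alpha)^{-1}|\det\alpha|_{F'}^{n/2-s}$. Now apply Proposition \ref{p:CY}, together with $|\det\alpha|_{F'}=q^{\deg\cE}$ and $d=\frac n2\deg\fL-\deg\cE$.
\end{proof}

\section{Shtukas for a ramified double cover}\label{s:sht}

\subsection{Hermitian bundles}\label{ss:herm}
For $d\ge0$, let $\cA_d$ be the stack of pairs $(\cE,a)$, where $\cE$ has rank $n$ and $a$ is a fiberwise nonsingular $\fL$-valued Hermitian form such that $Q=\cE^\vee/\cE$ has length $2d$. The stack of self-dual bundles is $\Bun=\cA_0$.

\begin{lemma}\label{l:A}
The stack $\cA_d$ is smooth of dimension $N_0+nd$, with $N_0$ independent of $d$.
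\end{lemma}
\begin{proof}
Let $\mathcal Herm(\cE)$ be the vector bundle on $X$ of $\fL$-valued Hermitian forms on $\cE$. Deformations of $(\cE,a)$ are governed by the complex $\nu_*\mathcal End(\cE)\to\mathcal Herm(\cE)$ in degrees $0,1$, with differential $\xi\mapsto a(\xi\cdot,\cdot)+a(\cdot,\xi\cdot)$. The cokernel is torsion, so $\mathbb H^2$ vanishes. Thus $\cA_d$ is smooth, and its dimension is the Euler characteristic of $\mathcal Herm(\cE)$ minus that of $\mathcal End(\cE)$. The latter is constant, and the former is a constant minus $n\deg\cE$.
\end{proof}

For an $S$-point of $\cA_d$, the sheaf $Q$ is finite and locally free over $S$. Let $\delta$ generate the ideal $\fL\otimes\omega_{X'}^{-1}$ near its support, with $\bar\delta=\ep\delta$. By residue duality,
\begin{equation}\label{resform}
(x,x')=\Res\big(\delta^{-1}a(x,x')\big)
\end{equation}
is a perfect $\cO_S$-bilinear form on $Q$, where $\Res$ is the sum of the residues along the support. It satisfies $(x',x)=\ep(x,x')$ and $(fx,x')=(x,\bar fx')$. If $\cE\subset\cF\subset\cE^\vee$ has $S$-flat quotients, then $(\cF/\cE)^\perp=\cF^\vee/\cE$. So self-dual bundles containing $\cE$ correspond to Lagrangian subbundles of $Q$ that are $\cO_{X'}$-submodules.

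\subsection{The Hecke stack}
\begin{defn}
An $S$-point of $\Hk$ consists of $x'\in X'(S)$ and bundles $\cF\supset\cF^\flat\subset\cF'$ on $X'\times S$, subject to the following conditions.
\begin{enumerate}
\item $\cF$ and $\cF'$ are points of $\Bun(S)$, and their forms agree on $\cF^\flat$.
\item $\cF/\cF^\flat$ and $\cF'/\cF^\flat$ are line bundles on the graphs of $x'$ and $\sigma x'$ respectively.
\item If $\ep=+$, then $\cF\ne\cF'$ inside $(\cF^\flat)^\vee$ over every geometric point of $S$.
\end{enumerate}
Let $p,p':\Hk\to\Bun$ record $\cF$ and $\cF'$.
\end{defn}

Condition (3) is automatic unless $x'$ is a ramification point.

\begin{prop}\label{p:Hk}
The maps $p$ and $p'$ are smooth and projective of relative dimension $n$. If $\ep=+$, then $(p,x'):\Hk\to\Bun\times X'$ is a $\mathbb P^{n-1}$-bundle.
\end{prop}
\begin{proof}
By symmetry we consider only $p$. The data $(x',\cF\supset\cF^\flat)$ form a $\mathbb P^{n-1}$-bundle $\mathcal P$ over $\Bun\times X'$. On $\mathcal P$ we have the rank two bundle $W=(\cF^\flat)^\vee/\cF^\flat$ with the form \eqref{resform}, and the isotropic line $\cF/\cF^\flat$. Locally let $y$ generate the anti-invariant part of $\nu_*\cO_{X'}$, and put $\lambda=y(x')$. Since $W$ is a sheaf on the divisor $x'+\sigma x'$, its module structure is determined by the skew-adjoint operator $y$. Choosing $\cF'$ amounts to choosing an isotropic line on which $y$ acts as $-\lambda$, subject to (3).

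If $\ep=+$, then $W$ has exactly one isotropic line complementary to $\cF/\cF^\flat$. A skew-adjoint operator preserves both lines, with opposite eigenvalues. So $\Hk=\mathcal P$.

If $\ep=-$, every line is isotropic. In a basis adapted to $\cF/\cF^\flat$ we have $y=\left(\begin{smallmatrix}\lambda&\mu\\0&-\lambda\end{smallmatrix}\right)$, and $\Hk$ is the locus $2\lambda z_0+\mu z_1=0$ in $\mathbb P(W)$. It suffices to see that $d\lambda$ and $d\mu$ are independent, relative to $\Bun$, wherever $\lambda=\mu=0$. At such a point $x'$ is a ramification point and $\lambda$ is a coordinate on $X'$. On the locus $\lambda=0$, the sheaf $\cF^\flat$ is given by a hyperplane $x^\perp$ in the orthogonal space $\cF|_{x'}$. Then $(\cF^\flat)^\vee$ is generated by $\cF$ and $x/y$, so $\mu$ is a unit times the value of the quadratic form at $x$. This equation defines a smooth quadric, as required.
\end{proof}

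\subsection{Shtukas and special cycles}\label{ss:fix}
For a correspondence $p,p':H\to N$ of derived stacks over $k$, let $\Fix^r(H)$ be the derived fiber product that parametrizes $(h_1,\dots,h_r)\in H^r$ with identifications
\[
p'(h_i)\simeq p(h_{i+1})\quad(1\le i<r),\qquad p'(h_r)\simeq\Fr(p(h_1)).
\]
For $r=0$ we take the derived fixed locus $N^{\Fr}$. This construction commutes with derived fiber products. Since Frobenius has zero differential, $N^{\Fr}$ has zero tangent complex. For the same reason, the tangent complex of $\Fix^r(H)$ is a successive extension of the $r$ pullbacks of the relative tangent complex of $p'$.

Define $\Sht^r=\Fix^r(\Hk)$. By Proposition \ref{p:Hk} it is a classical smooth Deligne--Mumford stack of dimension $rn$.

For a bundle $\cE$ of rank $m$ on $X'$, let $\cM_\cE\to\Bun$ and $\cM^\sharp_\cE\to\Hk$ be the derived total spaces of $\RHom(\cE,\cF)$ and $\RHom(\cE,\cF^\flat)$. The second is a correspondence on the first.

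\begin{defn}
Put $\cZ^r_\cE=\Fix^r(\cM_\cE^\sharp)$. The Hermitian form induced on $\cE$ is Frobenius invariant, hence locally constant. Let $\cZ^r_\cE(a)$ be the open and closed substack where it equals $a$.
\end{defn}

The relative tangent complex of $\cZ_\cE^r\to\Sht^r$ is a successive extension of the complexes $\Hom(\cE,\cF_i/\cF_i^\flat)[-1]$. So $\cZ^r_\cE(a)$ is quasi-smooth, and it has a virtual class $[\cZ^r_\cE(a)]$ of dimension $r(n-m)$ \cite{Kh}. By construction,
\[
\cZ^r_{\cE_1\oplus\cE_2}=\cZ^r_{\cE_1}\times_{\Sht^r}\cZ^r_{\cE_2}
\]
as derived stacks. When $\cE$ is a sum of line bundles, Theorem \ref{th:main} therefore computes the nonsingular part of an intersection of $n$ cycles of virtual codimension $r$ on $\Sht^r$.

\section{Lagrangian Springer fibers and intersection numbers}\label{s:int}

\subsection{The incidence operator and statement of the formula}\label{ss:model}
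Let $V$ and $\fg$ be as in Theorem \ref{th:local}. Let $Y$ be the scheme of pairs $(e,U)$, where $e\in\fg$ and $U\subset V$ is an $e$-stable Lagrangian. Let $Y^\sharp$ be the scheme of tuples $(e,U\supset U^\flat\subset U')$ such that
\begin{itemize}
\item $U,U'$ are Lagrangian, $U^\flat$ has dimension $d-1$, and all three are $e$-stable;
\item the eigenvalues of $e$ on $U/U^\flat$ and $U'/U^\flat$ have sum zero;
\item $U\ne U'$ at every geometric point, if $\ep=+$.
\end{itemize}
Forgetting $e$ exhibits $Y$ and $Y^\sharp$ as vector bundles over smooth projective varieties. For $Y^\sharp$, note that the conditions on the operator induced on $(U^\flat)^\perp/U^\flat$ always define a line in $\mathfrak{so}_2$ or $\mathfrak{sp}_2$. Both schemes are smooth of pure dimension $\dim\fg$, and projective over $\fg$.

Let $\pi:Y\to\fg$ be the projection and $K=R\pi_*\Ql$. The class of the correspondence $Y^\sharp\to Y\times_\fg Y$ defines an endomorphism $C$ of $K$. This is the operator in \eqref{GD}.

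Now let $(\cE,a)\in\cA_d(k)$. Using \eqref{coord} and the $k_v$-valued residue in \eqref{resform}, regard $Q_v$ as a $k_v$-vector space $V_v$ with an $\ep$-symmetric form. Multiplication by $y$ is an element $e_v$ of its Lie algebra $\fg_v$. The dimension of $V_v$ is even, because the determinant of a Gram matrix divided by $(\delta\,dy)^n$ lies in $F_v$.

\begin{theorem}\label{th:int}
The cycle $\cZ^r_\cE(a)$ is projective over $k$, and
\[
\sum_{r\ge0}\deg[\cZ^r_\cE(a)]\frac{t^r}{r!}=\prod_vG_{e_v}(t\deg v),
\]
where $G_{e_v}$ is formed over $k_v$.
\end{theorem}

\subsection{The moduli stack $\cM_d$}
Allow $\cE$ to vary in the stack $\Bun_n$ of bundles on $X'$ of rank $n$ and degree $\frac n2\deg\fL-d$, and require the maps from $\cE$ to be fiberwise injective. Then $\cM_\cE$ and $\cM_\cE^\sharp$ give derived stacks $\cM_d$ and $\cM_d^\sharp$. Their tangent complexes relative to $\Bun$ and $\Hk$ are $\RHom(\cE,\cF/\cE)$ and $\RHom(\cE,\cF^\flat/\cE)$. These are vector bundles of ranks $nd$ and $n(d-1)$; for $d=0$ the second stack is empty. By Lemma \ref{l:A} and Proposition \ref{p:Hk},
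\begin{equation}\label{samedim}
\cM_d,\ \cM_d^\sharp\text{ and }\cA_d\text{ are classical and smooth of the same dimension.}
\end{equation}
Pulling back the Hermitian form makes $\cM_d^\sharp$ a correspondence on $\cM_d$ over $\cA_d$. Write $\cM_z$ and $\cM^\sharp_z$ for the derived fibers over $z=(\cE,a)$.

\begin{lemma}\label{l:fiber}
We have $\cZ^r_\cE(a)\cong\Fix^r(\cM_z^\sharp)$.
\end{lemma}
\begin{proof}
As $\Fix^r$ commutes with fiber products, the nonsingular part of $\cZ^r_\cE$ is the fiber over $\cE$ of the composite
\[
\Fix^r(\cM_d^\sharp)\longrightarrow\cA_d^{\Fr}\longrightarrow\Bun_n^{\Fr}.
\]
Likewise $\Fix^r(\cM_z^\sharp)$ is the fiber of the first map over $z$. The last two stacks are \'etale over $k$. The fiber of the second map over $\cE$ is therefore the finite discrete set of nonsingular forms on $\cE$, and $a$ is one of its points.
\end{proof}

\subsection{Comparison with the Lie algebra}
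Let $\mathbf g$ and $\mathbf Y$ be the products, over the places $v$ with $Q_v\ne0$, of the Weil restrictions to $k$ of $\fg_v$ and of the scheme $Y_v$ attached to $V_v$. Over $\bar k$, the scheme $\mathbf Y$ has one factor for each pair $(v,\iota:k_v\to\bar k)$. Replace one factor by the corresponding $Y^\sharp$, and take the disjoint union over all pairs. The result descends to a correspondence $\mathbf Y^\sharp$ on $\mathbf Y$ over $\mathbf g$. Put $\mathbf e=(e_v)\in\mathbf g(k)$.

\begin{prop}\label{p:compare}
The correspondence $\cM_z^\sharp\rightrightarrows\cM_z$ is isomorphic to the derived fiber of $\mathbf Y^\sharp\rightrightarrows\mathbf Y$ over $\mathbf e$.
\end{prop}
\begin{proof}
Choose a smooth chart of $\cA_d$ with a $k$-point over $z$, for example by trivializing $\cE$ along a large divisor. Let $\Lambda$ be its completed local ring at that point, and $S=\operatorname{Spec}\Lambda$.

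Over $S$ the discriminant module splits as $\bigoplus_v\widetilde Q_v$. The summand $\widetilde Q_v$ is free over $\Lambda_v=\Lambda\otimes_kk_v$ and has a perfect $\ep$-symmetric form. As $\Lambda_v$ is complete and $2$ is invertible, there is an isometry $\widetilde Q_v\cong V_v\otimes_{k_v}\Lambda_v$ lifting the identity. Multiplication by $y$ then defines a map $S\to\mathbf g$ that sends the closed point to $\mathbf e$.

By Nakayama's lemma, the functions on $X'\times S$ near the support act on $\bigoplus\widetilde Q_v$ through the same algebra as $\prod_v\Lambda_v[y]$. So \S\ref{ss:herm} gives isomorphisms of classical $S$-schemes
\[
\cM_d\times_{\cA_d}S\cong\mathbf Y\times_{\mathbf g}S,\qquad\cM^\sharp_d\times_{\cA_d}S\cong\mathbf Y^\sharp\times_{\mathbf g}S,
\]
compatible with the two projections. In the second, the leg $x'$ is the character by which this algebra acts on $U/U^\flat$. Passing to $\sigma x'$ keeps $(v,\iota)$ and changes the sign of $y$.

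By \eqref{samedim}, the left sides have dimension $\dim\Lambda$ at all closed points. The right sides are cut out of the regular schemes $\mathbf Y\times S$ and $\mathbf Y^\sharp\times S$ by $\dim\mathbf g$ equations, in codimension $\dim\mathbf g$. These equations form regular sequences, so the classical fiber products on the right agree with the derived ones. Now take derived fibers over the closed point of $S$.
\end{proof}

\subsection{Proof of Theorem \ref{th:int}}
We use the following Lefschetz formula \cite[Proposition A.12]{YZ1}. Let $f:N\to B$ be a proper map of $k$-varieties, with $N$ smooth of pure dimension. Let $\zeta$ be a cycle class of dimension $\dim N$ on a correspondence that is proper over $N\times_BN$. For $b\in B(k)$, the part over $b$ of the refined intersection of $\zeta$ with the graph of Frobenius has degree $\Tr(\zeta\circ\Fr,(Rf_*\Ql)_{\bar b})$.

By Lemma \ref{l:fiber} and Proposition \ref{p:compare}, $\cZ^r_\cE(a)$ is the open and closed part of $\Fix^r(\mathbf Y^\sharp)$ over $\mathbf e\in\mathbf g^{\Fr}=\mathbf g(k)$. In particular it is projective. The virtual class of a derived intersection of smooth schemes is the refined intersection class \cite{Kh}. Here it is the intersection of the graph of Frobenius with the $r$-fold convolution of $[\mathbf Y^\sharp]$. Convolution of classes corresponds to composition of endomorphisms \cite[\S8.6]{CG}. Hence
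\[
\deg[\cZ^r_\cE(a)]=\Tr\big(\mathbf C^r\circ\Fr,\,H^*(\mathbf Y_{\mathbf e}\otimes\bar k,\Ql)\big),
\]
where $\mathbf C$ is induced by $\mathbf Y^\sharp$.

Under the K\"unneth isomorphism, $\mathbf C=\sum C_{v,\iota}$, so that $\exp(t\mathbf C)=\bigotimes\exp(tC_{v,\iota})$. Frobenius permutes the $\deg v$ factors belonging to $v$ cyclically. The trace on their tensor product is that of $\Fr^{\deg v}\circ\exp(t\deg v\cdot C_v)$ on a single factor, which is $G_{e_v}(t\deg v)$.\qed

\section{Fourier transforms of the two sides}\label{s:FT}

\subsection{The space $\sU$}
Return to a single space $V$ of dimension $2d>0$ over $k$. Write $x^*$ for the adjoint of $x\in\End(V)$. The trace form is nondegenerate on $\fg=\{x^*=-x\}$ and on $\{x^*=x\}$. Put $\psi(x)=\psi_0(x/2)$, and define the Fourier transform on $\fg(k)$ by $\widehat f(\xi)=\sum_ef(e)\psi(-\tr e\xi)$. Note that $\xi\in\fg$ has square zero if and only if its image is isotropic.

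\begin{defn}
Let $\sU$ be the space of functions $f$ on $\fg(k)$ such that
\begin{enumerate}
\item $f$ is invariant under the isometry group of $V$;
\item $\widehat f(\xi)=0$ if $\xi^2\ne0$;
\item if $\xi^2=0$, then $\widehat f(\xi)$ depends only on the image of $\xi$.
\end{enumerate}
\end{defn}

By Witt's theorem, $\widehat f(\xi)$ in (3) depends only on the rank of $\xi$. If $\ep=+$ this rank is even, and at most $d-1$ when $V$ is not split. So
\begin{equation}\label{dimU}
\dim\sU\le\begin{cases}d+1&\ep=-,\\\lfloor d/2\rfloor+1&\ep=+,\ V\text{ split},\\\lceil d/2\rceil&\ep=+,\ V\text{ not split}.\end{cases}
\end{equation}
Both functions in \eqref{GD} satisfy (1) by construction.

\subsection{The geometric side}
\begin{prop}\label{p:G}
For each $r$, the coefficient of $t^r$ in $G_e(t)$, as a function of $e$, lies in $\sU$.
\end{prop}
\begin{proof}
The algebra $\End(K)$ is finite-dimensional, so $K=\bigoplus_\lambda K_\lambda$ with $C-\lambda$ nilpotent on $K_\lambda$. Then $G_e(t)=\sum_\lambda\exp(\lambda t)f_\lambda(e)$, where $f_\lambda$ is the trace function of $K_\lambda$. We check (2) and (3) for $f_\lambda$.

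The scheme $Y$ is a subbundle of the trivial bundle with fiber $\fg$ over the Lagrangian Grassmannian. Its annihilator is $Y^\perp=\{(\xi,U):\operatorname{im}\xi\subset U\}$. Let $\rho:Y^\perp\to\fg$ be the projection. Up to shift and twist, the Fourier--Deligne transform of $K$ is $R\rho_*\Ql$ \cite[\S1.2]{La}. So $\widehat f_\lambda$ is a constant multiple of the trace function of a direct summand of $R\rho_*\Ql$.

The image of $\rho$ consists of elements of square zero, which gives (2). The elements $\xi$ with a given isotropic image $I$ form an open subset of a vector space. Over this subset $\rho$ is a constant family, whose fiber is the variety of Lagrangians containing $I$. The cohomology sheaves of $R\rho_*\Ql$ on it are pulled back from $\operatorname{Spec}k$, and hence so are their direct summands. This gives (3).
\end{proof}

\subsection{The analytic side}
\subsubsection{The singular series}
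Let $L=V\otimes k[y]$. For $\beta\in\End(V)\otimes k(y)$, put $\beta^\dagger=\sigma(\beta^*)$ and
\[
L_\beta=\{x\in L:\beta x\in L\},\qquad h(\beta)=\dim_kL/L_\beta.
\]
Let $\sB$ be the set of $\beta$ with $\beta^\dagger=\beta$ that vanish at $y=\infty$. Each has an expansion
\[
\beta=\beta_1y^{-1}+\beta_2y^{-2}+\cdots,\qquad\beta_1\in\fg.
\]
Only finitely many $\beta\in\sB$ have a given value of $h$, since the common denominator of the entries has degree at most $h(\beta)$. Define
\[
S_m(\xi)=\sum_{\substack{\beta\in\sB\\h(\beta)=m,\ \beta_1=\xi}}\psi(-\tr\beta_2).
\]

\begin{lemma}\label{l:series}
Each coefficient of $D_e(T)$ is a finite linear combination of the functions $e\mapsto\sum_\xi S_m(\xi)\psi(\tr e\xi)$.
\end{lemma}
\begin{proof}
We apply \S\ref{s:an} in rank $2d$, at the finite places $w$ of $k(y^2)$. Give $L$ the Hermitian form
\[
a_e(x,x')=(\bar x,(y-e)x')\,\delta\,dy.
\]
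Then $L^\vee=(y-e)^{-1}L$, and $x\mapsto(y-e)^{-1}x$ identifies $V$ with $L^\vee/L$. Under this identification $y$ acts as $e$, and \eqref{resform} is the negative of the given form. So $D_e(q^{-2s})$ is the product over $w$ of the integrals in Proposition \ref{p:CY}, as a formal power series in $q^{-s}$.

This product is a sum over $b\in\bigoplus_w\Herm_{2d}(F_w)/B_w$. Let $J$ be the Gram matrix of $V$. By partial fractions, $b\mapsto\beta=\delta bJ$ identifies the index set with $\sB$. We have $\tr(a_eb)=\tr((y-e)\beta)\,dy$. Taking residues,
\[
\psi_0\Big(-\sum_w\langle a_e,b_w\rangle\Big)=\psi(\tr e\beta_1-\tr\beta_2).
\]

It remains to show that the weight $\prod_w\Phi_w(w_0u(b_w),s)$ depends only on $h(\beta)$ and is divisible by $q^{-sh(\beta)}$. Write $h(\beta)=\sum_wh_w$, where $h_w$ is the dimension of the $w$-part of $L/L_\beta$. By \eqref{gH}, $g_\BH(b_w)=q^{-h_w}$. Unless $w=0$ and $\ep=-$, the only self-dual lattice is $\BH^d$, and the local weight is $\gamma_{\BH^d}(s)^{-1}q^{-(d+s)h_w}$. This settles the case $\ep=+$.

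Suppose $w=0$ and $\ep=-$. The second self-dual lattice $M$ is obtained from a diagonalization of $\BH^d$ by scaling one entry by a nonsquare of $k$. The Gauss integral of that rank one summand is the normalized Gauss sum of a nondegenerate quadratic form over $k$ in $h_0$ variables. Hence $g_M(b_0)=(-1)^{h_0}g_{\BH^d}(b_0)$.

For $w\ne0$ the number $h_w$ is even. At an inert place it is the dimension of a vector space over a quadratic extension of $k_w$. At a split place the two components of $b_w$ are transposes of each other. So $(-1)^{h_0}=(-1)^{h(\beta)}$, and the weight again has the required form.
\end{proof}

\subsubsection{A symmetry of the singular series}
\begin{lemma}\label{l:feedback}
Let $\beta\in\sB$, and let $c\in\End(V)[y]$ satisfy $c^\dagger=c$. Assume that $1+c\beta$ is regular and invertible at $y=\infty$. Then $\beta^c=\beta(1+c\beta)^{-1}$ lies in $\sB$, and
\[
h(\beta^c)=h(\beta),\qquad(\beta^c)^{-c}=\beta.
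\]
\end{lemma}
\begin{proof}
We have $(\beta^c)^\dagger=(1+\beta c)^{-1}\beta=\beta^c$, and $\beta^c$ vanishes at infinity. The last identity follows from $1-c\beta^c=(1+c\beta)^{-1}$.

The vectors $x$ and $\beta x$ both lie in $L$ if and only if $x+c\beta x$ and $\beta x$ do. Thus $L_{\beta^c}=(1+c\beta)L_\beta$. So $h(\beta^c)-h(\beta)$ is the degree of the divisor of $\det(1+c\beta)$ on the affine line. This is zero, because the determinant is a unit at infinity.
\end{proof}

\begin{prop}\label{p:D}
Each coefficient of $D_e(T)$, as a function of $e$, lies in $\sU$.
\end{prop}
\begin{proof}
By Lemma \ref{l:series}, it suffices to show that $S_m(\xi)$ vanishes if $\xi^2\ne0$, and depends only on the image of $\xi$ otherwise.

First take $c\in\End(V)$ with $c^*=c$. If $\beta_1=\xi$, then $\beta^c_1=\xi$ and $\beta^c_2=\beta_2-\xi c\xi$. By Lemma \ref{l:feedback},
\[
S_m(\xi)=\psi(\tr c\xi^2)\,S_m(\xi).
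\]
If $\xi^2\neq0$, we can choose $c$ so that the factor is not $1$, since $\xi^2$ is self-adjoint. Hence $S_m(\xi)=0$.

Next let $\xi$ and $\xi'$ have the same isotropic image $I$. Write $V=I\oplus V_0\oplus I'$, where $I'$ is isotropic and dual to $I$, and $V_0=(I\oplus I')^\perp$. Both $\xi$ and $\xi'$ kill $I\oplus V_0$ and map $I'$ isomorphically to $I$. Let $\theta\in\fg$ be $\xi'^{-1}-\xi^{-1}:I\to I'$, extended by zero on $V_0\oplus I'$.

The operator $g=1+\theta\xi$ is the identity on $I\oplus V_0$ and equals $\xi'^{-1}\xi$ on $I'$. Its adjoint $g^*=1+\xi\theta$ preserves $I$ and is the identity on $V_0\oplus I'$. In particular $g$ and $g^*$ commute.

Apply Lemma \ref{l:feedback} with $c=y\theta$ to any $\beta$ with $\beta_1=\xi$. The value of $1+c\beta$ at infinity is $g$, and expansion gives
\[
\beta^c_1=\xi g^{-1}=\xi',\qquad\beta_2^c=(1-\xi g^{-1}\theta)\beta_2g^{-1}=(g^*)^{-1}\beta_2g^{-1}.
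\]
Put $\beta'=g\beta^cg^*$. Then $h(\beta')=h(\beta)$, $\beta'_1=\xi'$ and $\tr\beta_2'=\tr\beta_2$. Both steps are invertible, so $\beta\mapsto\beta'$ matches the terms of $S_m(\xi)$ with those of $S_m(\xi')$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Comparison at regular elements}
For a closed point $w\neq0$ of $\operatorname{Spec}k[y^2]$, put $\eta(w)=1$ if $w$ is split and $\eta(w)=-1$ if it is inert.

\begin{lemma}\label{l:test}
Theorem \ref{th:local} holds in the following two cases.
\begin{enumerate}
\item The element $e$ has $2d$ distinct eigenvalues. Then $D_e(T)=\prod_w(1+\eta(w)T^{\deg w})$, the product being over the $w$ with $V_w\neq0$.
\item $d=2$, and $e$ has two Jordan blocks of size two, with eigenvalues $1$ and $-1$. Then $D_e(T)=1+T+T^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each nonzero $V_w$ has dimension two over $k_w$. Definition \ref{d:den} gives $1-T$ if $w$ is inert, and $(1-T)+2T$ if $w$ is split.

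The schemes $Y$ and $Y^\sharp$ are \'etale over $\fg$ near $e$. A stable Lagrangian is a choice of one eigenvalue from each pair $\pm\lambda_i$. So $K_{\bar e}=(\Ql^2)^{\otimes d}$ and $C=\sum_is_i$, where $s_i$ exchanges the two basis vectors of the $i$-th factor. Frobenius permutes the $j=\deg w$ factors belonging to $w$ cyclically. Its $j$-th power acts on such a factor as $1$ or $s_i$, according as $w$ is split or inert. The contribution of $w$ to $G_e(t)$ is therefore $\exp(jt)+\eta(w)\exp(-jt)$.

(2) Isotropic submodules correspond to pairs $I_1\subset I_2$ of submodules of one Jordan block. Sorting them by the length of $I_2/I_1$ gives
\[
D_e(T)=3T^2+2T(1-T)+(1-T)=1+T+T^2.
\]
The fiber $Y_e$ has three points, all rational, so $\pi$ is finite near $e$. The map from $K_{\bar e}$ to a geometric generic stalk $(\Ql^2)^{\otimes2}$ commutes with $C$. It is injective, and its image is the space of symmetric tensors, since two of the four generic Lagrangians specialize to the middle point. There $s_1+s_2$ has eigenvalues $2,0,-2$. Thus $G_e(t)=\exp(2t)+1+\exp(-2t)$.
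\end{proof}

\begin{lemma}\label{l:sep}
A function in $\sU$ that vanishes on the elements of Lemma \ref{l:test} is zero.
\end{lemma}
\begin{proof}
For $w\ne0$ with minimal polynomial $P_w$, give $k[y]/P_w(y^2)$ the form $\Tr(\delta\bar xx')$. It is nondegenerate and $\ep$-symmetric, and $y$ is skew-adjoint. An orthogonal sum over distinct points $w$ of total degree $d$ gives an operator as in Lemma \ref{l:test}(1). Call $\kappa=\prod\eta(w)$ its sign.

If $\ep=-$, the sum is isometric to $V$. If $\ep=+$, Frobenius preserves the two families of Lagrangians exactly when $\kappa=1$, by the description of its action above. So the sum is split exactly when $\kappa=1$.

There are both inert and split points $w\neq0$ of each degree $j$: take $\zeta$ and $\zeta^2$ for a generator $\zeta$ of $\mathbb F_{q^j}^\times$. So for each sign $\kappa$ we obtain elements with
\[
D_e(T)=1+\kappa T^d,\qquad D_e(T)=(1+T^j)(1+\kappa T^{d-j})\quad(0<j<d/2).
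\]
If $d$ is even we add one more element, of sign $1$. Unless $(q,d)=(3,2)$, there are at least three nonzero points of degree $d/2$. Two of them have the same value of $\eta$, and they give $(1\pm T^{d/2})^2$. If $(q,d)=(3,2)$ we use the element of Lemma \ref{l:test}(2), which exists on a split space.

The polynomials of sign $\kappa$ satisfy $T^dD_e(1/T)=\kappa D_e(T)$. Those of a given sign are linearly independent, as their coefficients in degrees at most $d/2$ show. So the entire list is linearly independent. It has $\lfloor d/2\rfloor+1$ members of sign $1$ and $\lceil d/2\rceil$ members of sign $-1$.

The number of these elements that live on $V$ is thus the bound in \eqref{dimU}. Consider evaluation at them, as a linear map on $\sU$. It is surjective, by Proposition \ref{p:D} and the independence just proved. By \eqref{dimU} it is injective.
\end{proof}

\subsection{Conclusion}
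\subsubsection{Proof of Theorem \ref{th:local}}
If $d=0$, both sides are $1$. Otherwise, Propositions \ref{p:G} and \ref{p:D} show that each Taylor coefficient of
\[
G_e(t)-\exp(dt)\,D_e(\exp(-2t))
\]
lies in $\sU$. It vanishes on the elements of Lemma \ref{l:test}, and hence everywhere by Lemma \ref{l:sep}.\qed

\subsubsection{Proof of Theorem \ref{th:main}}
Apply Theorem \ref{th:local} to $(V_v,e_v)$ over $k_v$. By \eqref{coord}, this $k_v[y]$-module is supported at the single rational point $y^2=c_v$. It is the module $Q_v$, with the same orthogonal complements of submodules. So $D_{e_v}(T)=\Den(T,Q_v)$. Setting $t=s\log q$ in Theorem \ref{th:int}, we obtain
\[
\sum_{r\ge0}\deg[\cZ^r_\cE(a)]\,\frac{(s\log q)^r}{r!}=q^{ds}\prod_v\Den(q_v^{-2s},Q_v).
\]
By Corollary \ref{c:Ea}, the right side is $\chi(\sigma\det\alpha)\,q^{-n\deg\cE/2}E_a(m(\alpha),s)$. Comparing Taylor coefficients at $s=0$ proves the formula. Projectivity is part of Theorem \ref{th:int}.\qed

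\end{document}
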